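\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Landis--Oleinik conjecture in the plane]{The Landis--Oleinik Conjecture for Parabolic Operators with Measurable Coefficients in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Landis--Oleinik conjecture is proved in two space dimensions, with no regularity assumption on the coefficients and no condition on them at infinity. Let $\partial_tu=\nabla\cdot(A\nabla u)-b\cdot\nabla u-Vu$ and $|u|\leq Ne^{N|x|^2}$ in $\R^2\times(0,T]$, where $A(x)$, $b(x)$, $V(x)$ are real, bounded and measurable and $A$ is symmetric and uniformly elliptic. If $|u(x,T)|\leq Ne^{-\varepsilon|x|^2\log^4(2+|x|)}$ for some $\varepsilon>0$, then $u\equiv0$. By known examples, this statement is false in higher dimensions, for time-dependent coefficients, and for Gaussian decay.
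\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an elliptic operator on $\R^n$,
$$
L=L_0+V,\qquad L_0=-\nabla\cdot(A\nabla)+b\cdot\nabla,
$$
whose coefficients are real measurable functions of $x$. The matrix $A(x)$ is symmetric, and for some $\Lambda\geq\lambda>0$ and $N>0$,
\begin{equation}\label{a1}
\lambda|\xi|^2\leq A(x)\xi\cdot\xi\leq\Lambda|\xi|^2\quad(\xi\in\R^n),\qquad |b|\leq N,\qquad |V|\leq N.
\end{equation}
Suppose that
\begin{equation}\label{LO}
\left\{
\begin{array}{ll}
\partial_tu+Lu=0 & \text{in } \R^n\times(0,T],\\
|u(x,t)|\leq N & \text{in } \R^n\times(0,T],\\
|u(x,T)|\leq Ne^{-|x|^{2+\varepsilon}} & \text{in } \R^n,
\end{array}
\right.
\end{equation}
with $\varepsilon>0$. In 1974 E. M. Landis and O. A. Oleinik \cite{LO} conjectured that $u\equiv0$, provided that the coefficients behave suitably at infinity. Finding the right conditions is part of the problem. The case $u(\cdot,T)=0$ is backward uniqueness, whose version in a half space underlies the regularity theorem of L. Escauriaza, G. Seregin and V. \v{S}ver\'ak \cite{ESS} for the Navier--Stokes equations.

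When $A$ is the identity, the conjecture was proved by L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega \cite{EKPV}. See \cite{AB} for a recent result on ancient solutions. When $A$ is variable, Tu A. Nguyen \cite{Tu} proved it for Lipschitz $A$ with $|\nabla A|\leq M(1+|x|)^{-1-\delta}$. J. Wu and L. Zhang weakened this decay to
\begin{equation}\label{WZ}
|\nabla A|\leq \frac{E}{|x|},\qquad E<E_0(n,\Lambda,\lambda),
\end{equation}
first for backward uniqueness in a half space \cite{WZ1}, and then for the conjecture in an exterior domain \cite{WZ2}. The papers \cite{EKPV,Tu,WZ2} use Carleman inequalities. They allow suitable time dependence, and they only need $u(\cdot,T)$ to decay faster than every Gaussian.

Wu and Zhang also asked whether decay of $\nabla A$ is necessary. They gave a time-independent example in a half plane, with no boundary condition, in which backward uniqueness fails when $E$ is large \cite{WZ1}. The examples of B. Davey and C. Jeznach \cite{DJ} on $\mathbb{T}^2\times\R$, which build on work of S. Krymskii, A. Logunov and F. Pagano, also suggest that \eqref{WZ} is the natural condition.

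We show that for the conjecture as it was posed, no condition is needed in the plane, and that $A$ need not even be continuous. Write
$$
\omega(\rho)=\rho^2\log^4(2+\rho).
$$
Weak solutions are taken in $C((0,T];L^2_{loc})\cap L^2_{loc}((0,T];H^1_{loc})$.

\begin{theorem}\label{thm1}
Let $n=2$, and let $A(x)$, $b(x)$, $V(x)$ satisfy \eqref{a1}. Assume that for some $\varepsilon>0$ the function $u$ satisfies
\begin{equation}\label{a2}
\left\{
\begin{array}{ll}
\partial_tu+Lu=0 & \text{in } \R^2\times(0,T],\\
|u(x,t)|\leq Ne^{N|x|^2} & \text{in } \R^2\times(0,T],\\
|u(x,T)|\leq Ne^{-\varepsilon\omega(|x|)} & \text{in } \R^2.
\end{array}
\right.
\end{equation}
Then $u\equiv0$. In particular, \eqref{LO} has only the zero solution when $n=2$.
\end{theorem}

Measurable coefficients can be reflected, so boundary value problems are included.

\begin{corollary}\label{cor}
Theorem \ref{thm1} remains true if $\R^2$ is replaced by a half plane, the domain above a Lipschitz graph, or a sector of any opening, and $u$ satisfies the homogeneous Dirichlet or conormal boundary condition.
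\end{corollary}

Known examples show that the remaining assumptions are needed.

\begin{itemize}
\item[i)] For $n\geq3$, N. Filonov \cite{Fil} constructed a uniformly elliptic H\"older continuous $A$ for which $-\nabla\cdot(A\nabla)$ has a compactly supported eigenfunction. This gives a nonzero solution of \eqref{LO}.
\item[ii)] For $n=2$ and $A=A(x,t)$, N. Mandache \cite{Man} constructed a nonzero, spatially periodic solution which vanishes at time $T$. The coefficients are again H\"older continuous.
\item[iii)] The heat kernel shows that $\omega(\rho)$ cannot be replaced by $\rho^2$.
\item[iv)] The example in \cite{WZ1} shows that the boundary condition in Corollary \ref{cor} cannot be omitted.
\end{itemize}
We do not claim that the logarithmic factor is optimal, and we do not treat exterior domains without boundary conditions.

The proof uses two elliptic estimates in place of Carleman inequalities. Multiplying $u$ by an exponential in $t$, we may replace the bound on $V$ in \eqref{a1} by
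\begin{equation}\label{a3}
\kappa_0\leq V\leq\kappa_0+2N,
\end{equation}
where $\kappa_0=\kappa_0(\lambda,\Lambda,N)\geq4$ is fixed in Appendix A. Then $L+\mu$ is invertible on $L^2$ for $\mu\geq0$. The first estimate turns superexponential decay of the resolvent into a bound for all negative powers of $L$.

\begin{proposition}\label{P1}
Let $n=2$, assume \eqref{a3}, and let $v$ be real with $|v(x)|\leq e^{-\varepsilon\omega(|x|)}$. Suppose that
\begin{equation}\label{superexp}
\sup_{0\leq\mu\leq1}\ \sup_{x\in\R^2}\ e^{k|x|}\,|(L+\mu)^{-1}v(x)|<\infty\quad\text{for every }k>0.
\end{equation}
Then there are $c,R_0>0$ such that
$$
|L^{-j}v(x)|\leq e^{-c\,\omega(|x|)}\quad\text{for all }j\geq1\text{ and }|x|\geq R_0.
$$
\end{proposition}

The second estimate limits the decay of solutions of weakly coupled systems.

\begin{proposition}\label{P2}
Let $\Theta,R\geq2$ and $m\geq1$. Suppose that $U\in H^1_{loc}\cap L^\infty(\R^2;\R^m)$ satisfies
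$$
|L_0U|\leq\Theta(1+|U|)\ \text{ in }\R^2,\qquad |U|\leq1\ \text{ in }\R^2\setminus B_R,
$$
where $L_0$ acts on each component. Then
\begin{equation}\label{P2est}
\sup|U|\leq\exp\big(C\,\Theta R^2\log(\Theta R)\big),
\end{equation}
where $C=C(\lambda,\Lambda,N)$ does not depend on $m$.
\end{proposition}

Proposition \ref{P2} is the main step. We apply it to $U=(\Theta^jL^{-j}v)_{j=1}^m$, with $v=u(\cdot,T)$ and $m\to\infty$. To prove it, we pass to a random real combination $w$ of the components of $U$. By planar topology, fast decay forces $w$ to have many closed level curves. On average, however, there are only $O(\Theta R^2)$ outermost ones at each height.

\begin{remark}
The proof of Proposition \ref{P1} uses a positive multiplier, a stream function and the similarity principle. This method is due to C. Kenig, L. Silvestre and J.-N. Wang \cite{KSW}, and it was extended to measurable coefficients in \cite{DW}. The geometry of nodal sets is central to the solution of the planar elliptic Landis conjecture by A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov \cite{LMNN}. These works concern one real equation. Our count of level curves uses G. Talenti's comparison of length and flux \cite{Tal}. Related counts appear in \cite{PS,NS}. The use of the Phragm\'en--Lindel\"of principle in complex time is in the spirit of \cite{CS}.
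\end{remark}

In Section 2 we deduce Theorem \ref{thm1} and Corollary \ref{cor} from the two propositions, which are proved in Section 3. Standard facts are collected in the Appendix. We freely use the local boundedness, H\"older, Harnack and weak Harnack estimates of \cite[Chapter 8]{GT}, and Meyers' theorem \cite{Mey} that gradients of solutions obey local $L^p$ estimates for some $p=p(\lambda,\Lambda)>2$.

\section{Proof of Theorem \ref{thm1}}

We assume \eqref{a3}, take $u$ real, and multiply it by a constant so that $v=u(\cdot,T)$ satisfies $|v|\leq e^{-\varepsilon\omega(|x|)}$. In this section constants may depend on all the data of the theorem, and $\|\cdot\|$ is the norm of $L^2(\R^2)$ or the operator norm.

Let $\Pi=\{z:\re z\geq1,\ |\im z|\leq C_0\sqrt{\re z}\}$. By Appendix A, for suitable $C_0$ the spectrum of $L$ lies in $\Pi$, the semigroup $e^{-tL}$ is holomorphic in $\re t>0$, and
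\begin{gather}
\|(L-z)^{-1}\|\leq1/\dist(z,\Pi),\label{S1}\\
\|e^{-tL}\|\leq e^{C(\im t)^2/\re t}\quad(\re t>0),\qquad \|e^{-tL}\|\leq e^{-t}\quad(t>0),\label{S2}\\
\|\one_{E}\,e^{-tL}\one_{E'}\|\leq e^{-c\dist(E,E')^2/|t|}\quad(|\arg t|\leq\pi/4),\label{S3}\\
\|L^{-1}f\|_\infty\leq\tfrac14\|f\|_\infty\quad(f\in L^2\cap L^\infty\text{ real}).\label{S4}
\end{gather}

\begin{lemma}\label{L1}
There is $\delta_0>0$, depending only on the bounds for the coefficients and for the growth of $u$, with the following property. Let $\delta=\min(\delta_0,T)/16$. Then $e^{-tL}v$ extends to a holomorphic $L^2_{loc}$-valued function $v(t)$ on $\{\re t>0\}\cup\{|t|<4\delta\}$. Moreover, $v(t)=u(\cdot,T+t)$ for $-4\delta<t\leq0$, and
\begin{equation}\label{growth}
\|v(t)\|_{L^2(B_R)}\leq Ce^{CR^2}\quad\text{for }|t|<4\delta,\ R>0.
\end{equation}
\end{lemma}

\begin{proof}
Put $f=u(\cdot,T-8\delta)$, and for $\tau=8\delta+t$ set
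$$
v(t)=\sum_Qe^{-\tau L}(\one_Qf),
$$
where $Q$ runs over the unit lattice squares. Let $0<|\tau|\leq\delta_0$ and $|\arg\tau|\leq\pi/4$. If $\delta_0$ is small, \eqref{S3} shows that the series converges in $L^2(B_R)$ uniformly in $\tau$, with the bound \eqref{growth}. This range of $\tau$ includes the disc $|t|<4\delta$.

For real $\tau$ the sum is a weak solution with initial value $f$. Weak solutions with $e^{-C|x|^2}u\in L^2$ are determined by their initial values \cite{Ar}. Hence the sum equals $u(\cdot,T+t)$ for $t\leq0$, and then equals $e^{-tL}v$ for $0<t<4\delta$.
\end{proof}

\begin{lemma}\label{L2}
The function $v$ satisfies \eqref{superexp}.
\end{lemma}

\begin{proof}
Let $|x_0|=R$ be large, let $\phi$ be supported in $B(x_0,1)$ with $\|\phi\|=1$, and put $g(t)=\langle v(t),\phi\rangle$. All bounds below are uniform in such $x_0$ and $\phi$.

Fix a small $s>0$. Split $v$ at $|x|=R/2$ and use \eqref{S3} on the inner part. For $R$ large depending on $s$, this gives $|g|\leq e^{-cR^2/s}$ on $[0,s]$. In the disc $|t|<4\delta$, the harmonic measure of $[0,s]$ is at least $c/\log(1/s)$ on $\{|t|\leq2\delta\}$. By \eqref{growth} and the two-constants theorem,
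$$
\log|g(t)|\leq CR^2-\frac{cR^2}{s\log(1/s)}\quad\text{for }|t|\leq2\delta.
$$
Since $s$ is arbitrary, for every $M$ there is $R_M$ such that
\begin{equation}\label{disc}
|g(t)|\leq e^{-MR^2}\quad\text{for }|t|\leq2\delta,\ R\geq R_M.
\end{equation}

Now fix $k\geq1$, and let $\sigma=kR$ and $D=\{|t-\sigma|<\sigma\}$. In $D$ we have $|t|^2<2\sigma\re t$, so $\log|g|\leq C\sigma$ by \eqref{S2}. Let $G$ be the Green function of $D$ with pole $\delta$. It is bounded by the Green function $\log|(t+\delta)/(t-\delta)|$ of the half plane, so $G\leq\log5<2$ on $|t-\delta|=\delta/2$. By \eqref{disc} and the maximum principle,
$$
\log|g|\leq C\sigma-\tfrac12MR^2G\quad\text{in }D\setminus\{|t-\delta|\leq\delta/2\}.
$$
For $\delta<t\leq\sigma$ we have $G(t)\geq G(\sigma)=\log\frac{\sigma}{\sigma-\delta}\geq\delta/\sigma$. Taking $M$ large depending on $k$, we obtain $|g|\leq e^{-kR}$ on $[0,\sigma]$. For $t\geq\sigma$ we use $|g(t)|\leq e^{-t}\|v\|$. Thus for $\mu\geq0$,
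$$
|\langle(L+\mu)^{-1}v,\phi\rangle|\leq\int_0^\infty|g|\,dt\leq(kR+\|v\|)e^{-kR}.
$$
This bounds $(L+\mu)^{-1}v$ in $L^2(B(x_0,1))$. The local boundedness estimate and \eqref{S4} give \eqref{superexp}.
\end{proof}

Since $L$ is not self-adjoint, a lower bound for $L^{-m}v$ needs an argument.

\begin{lemma}\label{L3}
If $v\neq0$, then $\|L^{-m}v\|\geq(\log m)^{-5m/2}$ for infinitely many $m$.
\end{lemma}

\begin{proof}
Suppose not. Then $Z(z)=\sum_{m\geq1}z^{m-1}L^{-m}v$ is entire, and $(L-z)Z(z)=v$. Splitting the sum at $m=\exp((2|z|)^{2/5})$, we find for large $|\zeta|$ that
$$
\|Z(\zeta^2)\|\leq\exp\exp(C|\zeta|^{4/5}).
$$
Every point of $\Pi$ has the form $\zeta_1^2$ with $|\im\zeta_1|\leq C_0/2$. If $|\im\zeta|\geq C_0/2+1$, then $|\zeta^2-\zeta_1^2|\geq1$, so $\|Z(\zeta^2)\|\leq\|v\|$ by \eqref{S1}. Since $4/5<1$, the Phragm\'en--Lindel\"of theorem gives the same bound in the remaining strip. Hence $Z$ is constant. By \eqref{S1} it tends to zero along the negative axis. So $Z=0$ and $v=0$.
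\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $v\neq0$. Take a large $m$ as in Lemma \ref{L3}, and set
$$
\Theta=2(\log m)^{5/2},\qquad R^2=m(\log m)^{-15/4},\qquad U=(\Theta^jL^{-j}v)_{j=1}^m.
$$
Then $U$ is bounded and $\|U\|\geq2^m$. Since $LU=\Theta(v,U_1,\dots,U_{m-1})$ and $|v|\leq1$, we have $|L_0U|\leq2\Theta(1+|U|)$.

By Lemma \ref{L2} and Proposition \ref{P1},
$$
|U(x)|\leq(2\Theta)^me^{-c\,\omega(|x|)}\quad\text{for }|x|\geq R_0.
$$
Here $m\log(2\Theta)=O(m\log\log m)$, while $\omega(R)\geq cm(\log m)^{1/4}$. So for large $m$, both the supremum and the $L^2$ norm of $U$ outside $B_R$ are at most $1$. Proposition \ref{P2} gives
$$
2^m\leq\|U\|\leq1+2R\exp\big(Cm(\log m)^{-1/4}\big),
$$
which is false for large $m$.

Hence $v=0$, and by Lemma \ref{L1} the function $u$ vanishes for $T-4\delta<t\leq T$. We apply Lemma \ref{L1} again with $T-2\delta$ in place of $T$, and continue. These times decrease to $0$, so $u\equiv0$.
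\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Use the map $(x_1,x_2)\mapsto(x_1,x_2-f(x_1))$ for the domain above the graph of $f$, and the map $(\rho,\theta)\mapsto(\rho,\pi\theta/\theta_0)$ for the sector $0<\theta<\theta_0$. Each has constant Jacobian and a bounded differential with bounded inverse, and each changes large $|x|$ by a bounded factor. So they preserve the hypotheses, with new constants, and we may work in $\{x_2>0\}$.

Let $S(x_1,x_2)=(x_1,-x_2)$. For $x_2<0$ put $A(x)=SA(Sx)S$, $b(x)=Sb(Sx)$ and $V(x)=V(Sx)$. The odd extension of $u$ in the Dirichlet case, or the even extension in the conormal case, satisfies the hypotheses of Theorem \ref{thm1}.
\end{proof}

\section{Proof of the Elliptic Estimates}

\subsection{Proof of Proposition \ref{P1}}

We identify $\R^2$ with $\mathbb{C}$. Let $\nu$ be measurable with $|\nu|\leq k_0<1$. We use two classical facts from \cite[Chapters 3 and 5]{AIM}, with constants depending on $k_0$.

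\begin{itemize}
\item[(B1)] If $p>2$ is close enough to $2$ and $f\in L^p$ has compact support, then $\bar\partial g-\nu\partial g=f$ has a solution $g\in W^{1,p}_{loc}$ with $|g(x)|\leq C|x|^{1-2/p}\|f\|_p$.
\item[(B2)] There is a homeomorphism $\chi$ of $\mathbb{C}$, with $\chi(0)=0$, such that every $H^1_{loc}$ solution of $\bar\partial G=\nu\partial G$ in a domain is a holomorphic function of $\chi$. For $K=(1+k_0)/(1-k_0)$ and $0<|x|\leq|y|$,
$$
C^{-1}|y/x|^{1/K}\leq|\chi(y)/\chi(x)|\leq C|y/x|^K.
$$
\end{itemize}

They imply a three circles inequality. Fix $q_0\geq2$ so that $|\chi(y)|\geq2|\chi(x)|$ whenever $|y|\geq q_0|x|$. Let $q\geq q_0$, and let $G$ be a solution near $\{R/q_0\leq|x|\leq qR\}$. Suppose that $|G|\leq1$ on the inner circle and $|G|\leq e^{-a}$ on the outer circle, where $a\geq0$. Then
\begin{equation}\label{three}
|G|\leq e^{-\vartheta a}\ \text{ on }|x|=R,\qquad\vartheta=c/\log q\in(0,1].
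\end{equation}
Indeed, let $r_1$ and $r_2$ be the maxima of $|\chi|$ on the inner and outer circles. The maximum principle in the variable $\chi$ gives $\log|G|\leq-a\log(|\chi|/r_1)/\log(r_2/r_1)$.

Now let $\mu\in[0,1]$ and $Z=(L+\mu)^{-1}v$. All estimates below are uniform in $\mu$.

\medskip
\emph{Step 1. A first order system.}
By Appendix B there is $\varphi>0$ with $(L^*+\mu)\varphi=0$ in $\R^2$ and
$$
|\log\varphi(x)|\leq C(1+|x|),\qquad\sup_x\|\nabla\log\varphi\|_{L^p(B(x,1))}\leq C.
$$
Here $p>2$ is small enough for (B1) and for Meyers' estimate. Set
\begin{gather*}
w=\varphi Z,\qquad \tilde b=2A\nabla\log\varphi+b,\\
X=A\nabla w-w\tilde b=\varphi A\nabla Z-Z(A\nabla\varphi+b\varphi).
\end{gather*}
The equations for $Z$ and $\varphi$ give $\nabla\cdot X=-\varphi v$. The radial field
$$
X_0(x)=-\frac{x}{|x|^2}\int_{|x|}^\infty(\varphi v)\Big(s\frac{x}{|x|}\Big)s\,ds
$$
satisfies $\nabla\cdot X_0=\varphi v$ for $x\neq0$, and $|X_0|\leq e^{-\varepsilon\omega(|x|)/2}$ for large $|x|$.

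So $Y=X+X_0$ is divergence free in $|x|>1$. By \eqref{superexp} and Meyers' estimate, $\|Y\|_{L^p(B(x,1))}$ decays faster than every exponential. In particular the flux of $Y$ around the origin is zero, and $Y=(\partial_2\tilde w,-\partial_1\tilde w)$ for a single-valued $\tilde w\in W^{1,p}_{loc}$. By Morrey's inequality, $\tilde w$ decays faster than every exponential after a constant is subtracted. Therefore $F=w+i\tilde w$ satisfies
\begin{equation}\label{Dinf}
D(R)/R\to\infty,\qquad\text{where }D(R)=-\log\max_{|x|=R}|F|\in(-\infty,\infty].
\end{equation}

We have $2|\bar\partial F|=|\nabla w-Y|$ and $2|\partial F|=|\nabla w+Y|$. Also $|\xi-A\xi|\leq k_0|\xi+A\xi|$ with $k_0=k_0(\lambda,\Lambda)<1$. Hence $|\bar\partial F|\leq k_0|\partial F|+|\tilde b||F|+|X_0|$, and we can write
$$
\bar\partial F-\nu\partial F=\alpha F+f,\qquad|\nu|\leq k_0,\quad|\alpha|\leq|\tilde b|,\quad|f|\leq|X_0|.
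$$
We put $\nu=0$ in the unit disc.

\medskip
\emph{Step 2. Improvement of the decay.}
Fix $q$ so large that $\vartheta q\geq2$. For large $R$ let $\mathcal A=\{R/(2q_0)<|x|<2qR\}$. Use (B1) to solve
$$
\bar\partial g-\nu\partial g=\alpha\one_{\mathcal A},\qquad\bar\partial F_1-\nu\partial F_1=e^{-g}f\one_{\mathcal A}.
$$
Since $\|\alpha\one_{\mathcal A}\|_p\leq CR^{2/p}$, in $\mathcal A$ we have $|g|\leq CR$ and $|F_1|\leq e^{CR-c_1\omega(R)}$. The function $G=e^{-g}F-F_1$ solves $\bar\partial G=\nu\partial G$ in $\mathcal A$, and $|F|\leq1$ there. Applying \eqref{three} to $e^{-CR}G$, we get
$$
D(R)\geq\vartheta\min\{D(qR),c_1\omega(R)\}-CR.
$$
By \eqref{Dinf}, for large $R$ the term $CR$ is at most half of the first term. Since $\vartheta/2\geq1/q$,
$$
\frac{D(R)}{R}\geq\min\Big\{\frac{D(qR)}{qR},\ \frac{c_1\omega(R)}{qR}\Big\}.
$$
We iterate along $R,qR,q^2R,\dots$. As $\omega(R)/R$ is increasing, \eqref{Dinf} yields $D(R)\geq c_1\omega(R)/q$. Dividing $w$ by $\varphi$, we obtain
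\begin{equation}\label{realmu}
|(L+\mu)^{-1}v(x)|\leq e^{-c\,\omega(|x|)}\quad\text{for }|x|\geq R_0,\ 0\leq\mu\leq1.
\end{equation}

\medskip
\emph{Step 3. Powers of $L^{-1}$.}
Fix $x$ with $|x|\geq R_0$. By \eqref{S4}, the series $\sum_{j\geq1}(-\mu)^{j-1}L^{-j}v(x)$ is holomorphic in $|\mu|<3$ and bounded there by $1$. On $[0,1]$ it equals $(L+\mu)^{-1}v(x)$. By \eqref{realmu} and the two-constants theorem, it is at most $e^{-c'\omega(|x|)}$ in modulus on $|\mu|=1$. Cauchy's inequalities finish the proof. \qed

\subsection{Proof of Proposition \ref{P2}}

In this subsection all constants depend only on $\lambda,\Lambda,N$. We may assume that $\Theta$ is large and that $\sup|U|>4$. Move a maximum point of $|U|$ to the origin, which at most doubles $R$. By Appendix C, after multiplying $\Theta$ by a constant, it is enough to bound $S=|U(0)|\geq1$ in the following situation. The coefficients $A$ and $b$ are smooth, $U$ is smooth near $\overline{B}_{R+3}$, and
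\begin{equation}\label{smooth}
\begin{gathered}
|L_0U|\leq\Theta r,\qquad r:=(1+|U|^2)^{1/2}\leq3S\quad\text{in }B_{R+3},\\
|U|\leq1\quad\text{in }B_{R+3}\setminus B_R.
\end{gathered}
\end{equation}
Since $r$ is a convex $1$-Lipschitz function of $U$,
\begin{equation}\label{Kato}
L_0r\leq\Theta r.
\end{equation}

By Appendix B there is a smooth $\varphi$ such that, with $J=A\nabla\varphi+b\varphi$,
\begin{equation}\label{mult}
c\leq\varphi\leq C,\qquad|\nabla\cdot J|\leq C,\qquad\sup_x\int_{B(x,1)}|J|^2\leq C.
\end{equation}
By Caccioppoli's inequality we can fix $R'\in[R+1,R+2]$ with $\int_{\partial B_{R'}}(|\nabla U|+|J|)\leq C\Theta R$. We write $B=B_{R'}$.

Let $\xi$ be a standard Gaussian vector in $\R^m$, and set
$$
w=\xi\cdot U,\qquad g=L_0w,\qquad X=\varphi A\nabla w-wJ.
$$
At each point $w$ and $g$ are centered Gaussian variables, with standard deviations $|U|$ and at most $\Theta r$. We have $\nabla\cdot X=-\varphi g-w\nabla\cdot J$, and so
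\begin{equation}\label{X}
|\nabla\cdot X|\leq C(|g|+|w|),\qquad X\cdot\nabla w\geq c(|\nabla w|^2+|X|^2)-C|J|^2w^2.
\end{equation}

If $\Psi\geq0$ is an even convex function of $\xi$, then
\begin{equation}\label{Gauss}
\E\big[\Psi\,\one_{\{|w(x)|\leq\ell\}}\big]\leq\frac{2\ell}{r(x)}\,\E\Psi\quad\text{for }\ell\geq1.
\end{equation}
Indeed, the conditional expectation of $\Psi$ given $w(x)$ is an even convex function of $w(x)$. It is therefore nondecreasing in $|w(x)|$, while the indicator is nonincreasing. So the left side is at most $\E\Psi\cdot\PP(|w(x)|\leq\ell)$, and this probability is at most $\min\{1,\ell/|U(x)|\}\leq2\ell/r(x)$.

Put $a=\max_{\partial B}|w|+\int_{\partial B}|X|$. The local boundedness estimate in $B_{R+3}\setminus B_R$ and the choice of $R'$ give $\E a\leq C\Theta R$. Hence there is $\ell_0=C\Theta R\geq1$ with
\begin{equation}\label{event}
\PP(a\geq\ell_0)\leq1/10.
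\end{equation}

In polar coordinates, with $e_\theta$ the angular unit vector, define
$$
\tilde w(\rho,\theta)=\int_\rho^{R'}X(\rho',\theta)\cdot e_\theta\,d\rho',\qquad F=\max\{|w|,|\tilde w|\}.
$$
For $\ell>a$ let $h_\ell(\theta)$ be the largest $\rho\leq R'$ with $F(\rho,\theta)\geq\ell$, or $0$ if there is none. This function is upper semicontinuous and less than $R'$. Put
$$
\Sigma_\ell=\{(\rho,\theta):h_\ell(\theta)<\rho<R'\}.
$$
Finally, for a regular value $s$ of $w$, let $\mathcal N(s)$ be the largest number of pairwise disjoint Jordan domains in $B$ on whose boundaries $w=s$.

We need the following two lemmas, which we prove afterwards.

\begin{lemma}\label{flux}
If $\ell>a$, then for almost every $t\in(\ell,2\ell)$,
$$
\int_{\Sigma_\ell}(|\nabla w|^2+|X|^2)\leq C\ell^2\big(R^2+\mathcal N(t)+\mathcal N(-t)\big)+C\ell\int_{B\cap\{|w|\leq2\ell\}}|g|.
$$
\end{lemma}

\begin{lemma}\label{count}
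For every $\ell\geq1$,
$$
\E\int_\ell^{2\ell}\big(\mathcal N(t)+\mathcal N(-t)\big)\,dt\leq C\ell\,\Theta R^2.
$$
\end{lemma}

The proof of Lemma \ref{count} gives a majorant of $\mathcal N$ that is measurable in $(t,\xi)$, and the integrals of $\mathcal N$ may be read as integrals of this majorant.

The H\"older estimate gives $\gamma>0$ such that, for $\delta\leq1/2$,
$$
\E\operatorname*{osc}_{B_\delta}w\leq C\delta^\gamma\,\E\big(\|w\|_{L^2(B_1)}+\|g\|_{L^2(B_1)}\big)\leq C\delta^\gamma\Theta S.
$$
Choose $\delta=(C'\Theta)^{-1/\gamma}$ so that this oscillation exceeds $S/4$ with probability at most $1/10$. Since $\PP(|w(0)|\geq S/2)>3/5$, it follows from \eqref{event} that the event
$$
\mathcal E=\{a<\ell_0,\ \ |w|\geq S/4\text{ in }B_\delta\}
$$
has probability at least $2/5$.

Let $\ell_k=2^k\ell_0$, and let $D$ be the largest integer with $\ell_D\leq S/4$. We may assume that $D\geq1$. On $\mathcal E$ the radii $\rho_k=h_{\ell_k}(\theta)$ satisfy $\delta\leq\rho_D<\dots<\rho_0<R'$ and $F(\rho_k,\theta)=\ell_k$ for every $\theta$. Thus
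$$
\frac{\ell_k^2}{4}\leq\Big(\int_{\rho_k}^{\rho_{k-1}}|\partial_\rho F|\,d\rho\Big)^2\leq\log\frac{\rho_{k-1}}{\rho_k}\int_{\rho_k}^{\rho_{k-1}}(|\nabla w|^2+|X|^2)\rho\,d\rho.
$$
The $D$ logarithms have sum at most $\log(R'/\delta)\leq C\log(\Theta R)$, so their reciprocals have sum at least $cD^2/\log(\Theta R)$. Integrating in $\theta$, we get
\begin{equation}\label{lower}
\frac{cD^2}{\log(\Theta R)}\leq\sum_{k=1}^D\ell_k^{-2}\int_{\Sigma_{\ell_k}}(|\nabla w|^2+|X|^2)\quad\text{on }\mathcal E.
\end{equation}
By Lemma \ref{flux}, on $\mathcal E$ the right side is at most a constant times
$$
\sum_{k=1}^D\Big(R^2+\frac1{\ell_k}\int_{\ell_k}^{2\ell_k}\big(\mathcal N(t)+\mathcal N(-t)\big)dt+\frac1{\ell_k}\int_{B\cap\{|w|\leq2\ell_k\}}|g|\Big).
$$
This sum has expectation at most $CD\Theta R^2$, by Lemma \ref{count} and by \eqref{Gauss} with $\Psi=|g(x)|$. Comparison with \eqref{lower} gives $D\leq C\Theta R^2\log(\Theta R)$. Since $S\leq2^{D+3}\ell_0$, this proves \eqref{P2est}. \qed

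\begin{proof}[Proof of Lemma \ref{flux}]
Fix $t\in(\ell,2\ell)$ such that $\pm t$ are regular values of $w$. The function $h_\ell$ is a decreasing limit of smooth periodic functions $h$ with $h_\ell<h<R'$. It is therefore enough to estimate the integral over $\Sigma=B\setminus\overline Q$, where $Q=\{\rho<h(\theta)\}$ for such an $h$. On $\overline\Sigma$ we have $|w|,|\tilde w|<\ell$. By \eqref{X} and $a<\ell$,
\begin{equation}\label{I}
I:=\int_{B\cap\{|w|\leq2\ell\}}|\nabla\cdot X|+\int_{\partial B}|X|\leq C\ell R^2+C\int_{B\cap\{|w|\leq2\ell\}}|g|.
\end{equation}

Let $\mathbf n$ be the outer normal of $Q$. If $\partial Q$ is divided into $k$ arcs $\Gamma_i$, then
\begin{equation}\label{arcs}
\sum_{i=1}^k\Big|\int_{\Gamma_i}X\cdot\mathbf n\Big|\leq2k\ell+I.
\end{equation}
This is the divergence theorem in the sectors of $\Sigma$ lying over the arcs, because the flux through each radial side is, up to sign, a value of $\tilde w$.

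Let $s\in(-\ell,\ell)$ be a regular value of both $w$ and $w|_{\partial Q}$. The set $\{w=s\}\cap\overline Q$ consists of finitely many disjoint closed curves and chords, where a chord is an arc with both ends on $\partial Q$. The chords alone cut $Q$ into Jordan domains, which we call faces. Joining two faces when they share a chord, we obtain a tree. In a thin collar inside the boundary of a face $P$, the function $w-s$ has a constant sign $\sigma(P)$. Put $\Phi(P)=\int_{\partial P\cap\partial Q}X\cdot\mathbf n$, so that
$$
\int_{\partial Q}\sgn(w-s)\,X\cdot\mathbf n=\sum_P\sigma(P)\Phi(P).
$$

Call $P$ marked if $|w|>t$ somewhere in $P$. Since $|w|<\ell$ on $\partial P$, a marked face contains a Jordan domain with $w=t$ or $w=-t$ on its boundary. So the number $\nu$ of marked faces is at most $\mathcal N(t)+\mathcal N(-t)$.

Along a chord, the outer normal of $P$ is $-\sigma(P)\nabla w/|\nabla w|$. The divergence theorem in $P$ gives
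\begin{equation}\label{face}
-\sigma(P)\Phi(P)\leq\int_P|\nabla\cdot X|+\int_{\partial P\cap Q}\frac{(X\cdot\nabla w)_-}{|\nabla w|},
\end{equation}
where $y_-=\max\{-y,0\}$. We use this only for unmarked faces, which lie in $\{|w|\leq2\ell\}$.

If $\nu\geq1$, remove $\nu-1$ edges from the tree so that each remaining component contains exactly one marked face. Let $\tau(P)$ be the sign $\sigma$ of the marked face in the component of $P$. If $\nu=0$, let $\tau\equiv1$. Along $\partial Q$, the sign $\tau$ changes only at the ends of the removed chords. By \eqref{arcs},
$$
\Big|\sum_P\tau(P)\Phi(P)\Big|\leq C(\nu+1)\ell+I.
$$
Moreover,
$$
-\sum_P\sigma(P)\Phi(P)=-\sum_P\tau(P)\Phi(P)-2\sum_{\tau(P)\neq\sigma(P)}\sigma(P)\Phi(P),
$$
and every face in the last sum is unmarked. Hence \eqref{face} gives
$$
-\int_{\partial Q}\sgn(w-s)\,X\cdot\mathbf n\leq C(\nu+1)\ell+3I+4\int_{B\cap\{w=s\}}\frac{(X\cdot\nabla w)_-}{|\nabla w|}.
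$$

On $\partial Q$ we have $w=\frac12\int_{-\ell}^\ell\sgn(w-s)\,ds$. We integrate the last inequality in $s$ and use the coarea formula. By \eqref{X} and \eqref{mult}, the integral of $(X\cdot\nabla w)_-$ over $B\cap\{|w|\leq\ell\}$ is at most $C\ell^2R^2$. Integration by parts in $\Sigma$ now gives
$$
\int_\Sigma X\cdot\nabla w\leq\ell I-\int_{\partial Q}wX\cdot\mathbf n\leq C\ell^2\big(R^2+\mathcal N(t)+\mathcal N(-t)\big)+C\ell I.
$$
The lemma follows from \eqref{X}, \eqref{mult} and \eqref{I}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
By the symmetry $\xi\mapsto-\xi$ it is enough to treat $\mathcal N(s)$ for $s\in(\ell,2\ell)$. Put $H=1+|g|/(\Theta r)$, and for $x\in\overline B$ and $0<\delta\leq1$ let
$$
M(x,\delta)=\sup_{B(x,\delta)}r,\qquad K(x)=\sup_{0<\delta\leq1}\Big(\frac1{\pi\delta^2}\int_{B(x,\delta)}H^2\Big)^{1/2}.
$$
The function $M$ is not random, and $K(x)\geq1$ is an even convex function of $\xi$. Since $\E H^6\leq C$ at each point, the maximal theorem in $L^3$ gives
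\begin{equation}\label{K}
\int_B\E K^6\,dx\leq CR^2.
\end{equation}

Fix $\xi$, a regular value $s$, and a disjoint family of $\mathcal N(s)$ Jordan domains. Their boundaries are smooth and pairwise disjoint. Let $d_0=(\eta/\Theta)^{1/2}$, where the constant $\eta\in(0,1/8)$ is fixed in Step 2. As $\Theta$ is large, $d_0$ is as small as we need, and in particular $32d_0\leq1$. At most $C\Theta R^2$ of the domains contain a disc of radius $d_0$. Let $\Omega$ be one of the others.

\medskip
\emph{Step 1. Choice of a disc in $\Omega$.}
Let $d(x)=\dist(x,\partial\Omega)$ and $W=(w-s)\one_\Omega$. Since $\Omega$ is simply connected, Hardy's inequality
$$
\int_\Omega f^2d^{-2}\leq16\int_\Omega|\nabla f|^2,\qquad f\in H^1_0(\Omega),
$$
holds by a theorem of A. Ancona \cite{An}. For $0<\alpha<1/4$ put $f=d^{-\alpha}W$, and test $L_0W=g$ in $\Omega$ with $d^{-2\alpha}W\in H^1_0(\Omega)$. This gives
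$$
\int_\Omega\Big(\lambda|\nabla f|^2-\alpha^2\Lambda\frac{f^2}{d^2}\Big)\leq\int_\Omega\Big(Nd_0\Big(|\nabla f|+\frac{|f|}d\Big)+|g|d^{1-\alpha}\Big)\frac{|f|}d.
$$
Fix $\alpha$ small. Since $d_0$ is small and $|g|\leq\Theta Hr$, Hardy's inequality yields
\begin{equation}\label{Hardy}
\int_\Omega d^{-2\alpha}\Big(|\nabla W|^2+\frac{W^2}{d^2}+\Theta^2d^2r^2\Big)\leq C\Theta^2\int_\Omega d^{2-2\alpha}H^2r^2.
\end{equation}

For $y\in\Omega$, with $d=d(y)$, let
\begin{gather*}
I_1(y)=\int_{B(y,10d)}|\nabla W|^2+\int_{B(y,d/2)}\big(d^{-2}W^2+\Theta^2d^2r^2\big),\\
I_2(y)=\Theta^2d^2\int_{B(y,d/8)}H^2r^2.
\end{gather*}
We integrate both against $d(y)^{-2-2\alpha}dy$. If $x\in\Omega$ and $|x-y|<10d(y)$, then $d(y)\geq\max\{d(x),|x-y|\}/11$. Therefore
$$
\int_{\{y\in\Omega:\ |x-y|<10d(y)\}}d(y)^{-2-2\alpha}dy\leq Cd(x)^{-2\alpha}.
$$
In the other terms $d(x)$ and $d(y)$ are comparable. By Fubini's theorem, the integral of $I_1$ is at most $C$ times the left side of \eqref{Hardy}, and the integral of $I_2$ is at least $c$ times the right side. So there is $y\in\Omega$ with $I_1(y)\leq CI_2(y)$.

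Fix this $y$, and write
$$
d=d(y),\qquad M_0=M(y,d/8),\qquad\beta=\Big(\frac1{\pi(10d)^2}\int_{B(y,10d)}H^2\Big)^{1/2}.
$$
Then $1\leq\beta\leq2K(x)$ for $x\in\overline B\cap B(y,10d)$, and
\begin{equation}\label{good}
I_1(y)\leq C(\beta\Theta d^2M_0)^2.
\end{equation}
We call $\Omega$ flat if $M(y,3d/8)\geq(1-\eta)M(y,10d)$.

\medskip
\emph{Step 2. The flat domains.}
Let $M_1=M(y,10d)$ and $z=(1+\eta)M_1-r$. In $B(y,10d)$ we have $z\geq\eta M_1$. By \eqref{Kato} and $\Theta d^2\leq\eta$,
$$
L_0z\geq-\Theta M_1\geq-z/d^2.
$$
Flatness gives $\inf_{B(y,d)}z\leq2\eta M_1$. The weak Harnack inequality and the logarithmic Caccioppoli inequality show that
\begin{equation}\label{z}
\int_{B(y,4d)}z\leq C\eta M_1d^2,\qquad\int_{B(y,4d)}|\nabla\log z|^2\leq C,
\end{equation}
with $C$ independent of $\eta$.

Consider the lines of a given direction that meet $\{r\leq M_1/2\}\cap\overline{B}(y,3d)$. Each meets $B(y,4d)$ in a segment of length between $d$ and $8d$, which contains a point where $z\geq M_1/2$. Either $z\geq\sqrt\eta M_1$ on the whole segment, or the integral of $|\nabla\log z|^2$ along it is at least $(8d)^{-1}\log^2(2\sqrt\eta)$. By \eqref{z}, these lines have total transversal measure at most
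$$
Cd\big(\sqrt\eta+\log^{-2}(2\sqrt\eta)\big).
$$
We fix $\eta$ so that this is at most $d$.

The curve $\partial\Omega$ surrounds $B(y,d)$ and touches its boundary. Hence $\partial\Omega\cap\overline B(y,3d)$ contains a connected set of diameter at least $2d$. Projecting onto a suitable line, we see that
$$
\Gamma=\partial\Omega\cap\overline B(y,3d)\cap\{r>M_1/2\}
$$
has length at least $d$.

The normal derivative of $w$ has one sign on $\partial\Omega$, since $s$ is regular and $\partial\Omega$ is connected. Let $\zeta\geq0$ be a standard cut-off function supported in $B(y,4d)$ and equal to $1$ on $B(y,3d)$. By \eqref{good} and $|g|\leq\Theta HM_1$,
$$
\lambda\int_\Gamma|\nabla w|\leq\Big|\int_\Omega\big(A\nabla w\cdot\nabla\zeta+\zeta(b\cdot\nabla w-g)\big)\Big|\leq C\beta\Theta d^2M_1.
$$
The Cauchy inequality gives
$$
\int_\Gamma\frac{Kr}{|\nabla w|}\geq\frac{\beta M_1}{4}\cdot\frac{d^2}{\int_\Gamma|\nabla w|}\geq\frac c\Theta.
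$$
So the number of flat domains is at most
$$
\mathcal N_1(s)=C\Theta\int_{\overline B\cap\{w=s\}}\frac{Kr}{|\nabla w|}.
$$
By the coarea formula, \eqref{Gauss} and \eqref{K},
\begin{equation}\label{N1}
\E\int_\ell^{2\ell}\mathcal N_1(s)\,ds\leq C\Theta\int_Br\,\E\big[K\one_{\{|w|\leq2\ell\}}\big]dx\leq C\ell\,\Theta R^2.
\end{equation}

\medskip
\emph{Step 3. The remaining domains.}
Suppose that $\Omega$ is not flat. The local boundedness estimate for the subsolution $r$, together with \eqref{good}, gives
$$
M(y,3d/8)\leq C\beta M_0,\qquad M_0^2d^2\leq C\int_{B(y,d/4)}r^2.
$$
It follows that $r\geq cM_0$ on a subset of $B(y,d/4)$ of measure at least $cd^2/\beta^2$. By \eqref{good} and Chebyshev's inequality, $|W|\leq C\beta^2\Theta d^2M_0$ on at least half of this subset. Call the resulting set $\Omega'$.

Choose an integer $i\geq0$ with $2^i\leq\beta<2^{i+1}$, and a dyadic number $\delta$ with $d/16<\delta\leq d/8$. Then $|\Omega'|\geq c4^{-i}\delta^2$. For $x\in\Omega'$ we have $B(x,\delta)\subset B(y,3d/8)$ and $B(y,10d)\subset B(x,256\delta)$. Hence
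\begin{gather}
K(x)\geq2^{i-1},\qquad|w(x)-s|\leq C4^i\Theta\delta^2r(x),\label{c1}\\
M(x,\delta)\leq C2^ir(x),\qquad M(x,\delta)\leq(1-\eta)M(x,256\delta).\label{c2}
\end{gather}

For any $x\in B$, let $\mathcal D_i(x)$ be the set of dyadic $\delta\leq2^{-8}$ that satisfy \eqref{c2}. This set does not depend on $\xi$ or $s$, and
\begin{equation}\label{scales}
\#\mathcal D_i(x)\leq C(i+1).
\end{equation}
Indeed, on $\mathcal D_i(x)$ the nondecreasing function $M(x,\cdot)$ takes values in $[r(x),C2^ir(x)]$, and it grows by at least the factor $(1-\eta)^{-1}$ each time we advance by eight elements.

The sets $\Omega'$ belonging to different domains are disjoint. By \eqref{c1}, the number of domains considered in this step is therefore at most
$$
\mathcal N_2(s)=C\sum_{i\geq0}\int_B\ \sum_{\delta\in\mathcal D_i(x)}\frac{4^i}{\delta^2}\Big(\frac{K(x)}{2^i}\Big)^6\one_{\{|w(x)-s|\leq C4^i\Theta\delta^2r(x)\}}\,dx.
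$$
For any $t>0$,
$$
\int_\ell^{2\ell}\one_{\{|w(x)-s|\leq t\}}\,ds\leq2\min\{t,\ell\}\,\one_{\{|w(x)|\leq3\max\{t,\ell\}\}}.
$$
By \eqref{Gauss}, the expectation of $K(x)^6$ times this quantity is at most $12t\ell\,\E K(x)^6/r(x)$. We take $t=C4^i\Theta\delta^2r(x)$ and use \eqref{scales} and \eqref{K}:
\begin{equation}\label{N2}
\E\int_\ell^{2\ell}\mathcal N_2(s)\,ds\leq C\ell\,\Theta\sum_{i\geq0}(i+1)4^{-i}\int_B\E K^6\,dx\leq C\ell\,\Theta R^2.
\end{equation}
Since $\mathcal N\leq C\Theta R^2+\mathcal N_1+\mathcal N_2$, the lemma follows from \eqref{N1} and \eqref{N2}.
\end{proof}

\section{Appendix}

\emph{Appendix A: The semigroup of $L$.}

The operator $L$ is defined on $L^2$ by the form
$$
\mathfrak a(f,g)=\int\big(A\nabla f\cdot\nabla\bar g+(b\cdot\nabla f)\bar g+Vf\bar g\big),\qquad f,g\in H^1(\R^2).
$$
Let $\mathfrak q(f)=\int(A\nabla f\cdot\nabla\bar f+V|f|^2)$, which is real because $A$ is symmetric. If $\kappa_0\geq4$ is large enough, then for every bounded real Lipschitz $\psi$ with $|\nabla\psi|\leq\alpha$, the Cauchy inequality gives
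\begin{equation}\label{form}
|\mathfrak a(e^{-\psi}f,e^\psi f)-\mathfrak q(f)|\leq\tfrac12\mathfrak q(f)+C\alpha^2\|f\|^2.
\end{equation}

Take $\psi=0$. Then $\mathfrak a$ is coercive. Since $|\im\mathfrak a(f,f)|\leq N\|\nabla f\|\|f\|$, its numerical range lies in the convex set $\Pi$. This gives \eqref{S1}. It also shows that $e^{-tL}$ is holomorphic in $\re t>0$ with $\|e^{-tL}\|\leq\sup_{z\in\Pi}|e^{-tz}|$, which gives \eqref{S2}.

For \eqref{S3} we use the method of E. B. Davies \cite{Dav}. If $|\theta|\leq\pi/4$, then \eqref{form} gives $\re\big(e^{i\theta}\mathfrak a(e^{-\psi}f,e^\psi f)\big)\geq-C\alpha^2\|f\|^2$. Hence $\|e^\psi e^{-tL}e^{-\psi}\|\leq e^{C\alpha^2|t|}$ for $|\arg t|\leq\pi/4$. Take $\psi=\alpha\min\{\dist(\cdot,E'),\dist(E,E')\}$ and optimize in $\alpha$.

For \eqref{S4}, let $Z=L^{-1}f$ and $k=\|f\|_\infty/\kappa_0$. Then
$$
\mathfrak a\big((Z-k)_+,(Z-k)_+\big)=\int(f-Vk)(Z-k)_+\leq0,
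$$
so $Z\leq k$. The same argument applies to $-f$, and to $L+\mu$ with $\mu\geq0$.

\medskip
\emph{Appendix B: Two positive multipliers.}

For Section 3.1, solve $(L^*+\mu)\varphi_j=0$ in $B_j$ with $\varphi_j=1$ on $\partial B_j$. Coercivity gives existence, and testing with the negative part gives $\varphi_j\geq0$. By the Harnack, H\"older and Caccioppoli inequalities, a subsequence of $\varphi_j/\varphi_j(0)$ converges to a positive solution $\varphi$ in $\R^2$ with $\varphi(0)=1$. Harnack's inequality on unit discs gives $|\log\varphi|\leq C(1+|x|)$. Together with Meyers' estimate, it also gives the bound on $\nabla\log\varphi$.

For Section 3.2, let $p_t(x,y)$ be the kernel of $e^{-tL_0}$. Aronson's estimates \cite{Ar} state that for $0<t\leq1$,
$$
ct^{-1}e^{-C|x-y|^2/t}\leq p_t(x,y)\leq Ct^{-1}e^{-c|x-y|^2/t},
$$
with constants depending only on $\lambda,\Lambda,N$. Thus $\int p_t(x,y)dx$ is at least $c$ for $t\leq1$, and by the semigroup property it is at most $Ce^{Ct}$ for all $t$. For a large constant $\kappa$, the function
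$$
\varphi(y)=\int_0^\infty e^{-\kappa t}\int p_t(x,y)\,dx\,dt
$$
satisfies $c\leq\varphi\leq C$ and $(L_0^*+\kappa)\varphi=1$. This equation says that $\nabla\cdot J=\kappa\varphi-1$. Caccioppoli's inequality gives the last bound in \eqref{mult}. If $A$ and $b$ are smooth, so is $\varphi$.

\medskip
\emph{Appendix C: Reduction to smooth coefficients.}

Let $U$ be as in Proposition \ref{P2}, with $|U(0)|=\max|U|>4$, and put $G=L_0U$. Since $G$ is bounded, $U$ is continuous and $\nabla U\in L^p_{loc}$ for some $p>2$. Let $A_\tau,b_\tau,G_\tau$ be mollifications, and let $L_{0,\tau}$ be the operator with coefficients $A_\tau,b_\tau$. These satisfy the bounds in \eqref{a1}.

Solve $L_{0,\tau}U_\tau=G_\tau$ in $B_{R+4}$ with $U_\tau-U\in H^1_0$; see \cite[Theorem 8.3]{GT}. Then $U_\tau$ is smooth in $B_{R+4}$, and
$$
L_{0,\tau}(U_\tau-U)=\nabla\cdot\big((A_\tau-A)\nabla U\big)-(b_\tau-b)\cdot\nabla U+(G_\tau-G).
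$$
The field under the divergence and the last two terms tend to zero in $L^p(B_{R+4})$. By \cite[Theorem 8.16]{GT}, $U_\tau\to U$ uniformly. By uniform continuity, $|G_\tau|\leq\Theta(2+|U_\tau|)$ for small $\tau$. Hence for small $\tau$ the function $U_\tau/2$ satisfies \eqref{smooth} with $C\Theta$ in place of $\Theta$, and its norm at the origin is at least $\frac14\max|U|$.

\end{document}
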